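\documentclass[11pt]{amsart}

\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[Conjugacy of diffeomorphisms is complete]{Conjugacy of diffeomorphisms on manifolds is a complete orbit equivalence relation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Borel complexity of topological conjugacy of $C^\infty$-diffeomorphisms on every manifold of dimension at least $2$: it is Borel bireducible with the complete orbit equivalence relation. The same construction shows that the homeomorphism relation of one-dimensional continua in the plane has this complexity too.
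\end{abstract}

\maketitle

\section{Introduction}

Classification problems are compared by means of Borel reducibility (see \cite{Gao}). Given equivalence relations $E$ and $F$ on Polish spaces $X$ and $Y$, we write $E\leq_B F$ if some Borel map $f:X\to Y$ satisfies
$$
x_1\,E\,x_2\iff f(x_1)\,F\,f(x_2).
$$
Such a map is a \textbf{Borel reduction}, and $E$ and $F$ are \textbf{Borel bireducible} if $E\leq_B F\leq_B E$. A Borel action of a Polish group $G$ on $X$ induces an \textbf{orbit equivalence relation} $E^X_G$. There are two standard benchmarks among these relations.
\begin{enumerate}
\item A relation is \textbf{classifiable by countable structures} if it reduces to an orbit equivalence relation of $S_\infty$.
\item An orbit equivalence relation is \textbf{complete} if every orbit equivalence relation, of every Polish group, reduces to it.
\end{enumerate}
Complete relations exist and are mutually bireducible. We denote one of them by $E_{G_\infty}$. It is not Borel, and it is not classifiable by countable structures \cite{Gao,Hjorth}. Problems known to have this complexity include isomorphism of separable C*-algebras \cite{Sabok}, homeomorphism of compact metric spaces \cite{Zielinski}, conjugacy of homeomorphisms of the Hilbert cube \cite{BV} and, very recently, conjugacy of minimal compact systems \cite{Dai}. None of these problems puts a bound on the dimension of the spaces involved.

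Smale \cite{Smale} asked for a classification of the diffeomorphisms of a manifold up to topological conjugacy. Several lower bounds for this problem are known. Hjorth \cite{Hjorth} showed that homeomorphisms of the square are not classifiable by countable structures. For $C^\infty$-diffeomorphisms, Foreman and Gorodetski \cite{FG} reduced $E_0$ to conjugacy in dimension at least $2$, and graph isomorphism in dimension at least $5$. The resulting non-Borelness was later extended to all dimensions, by them and independently by Vejnar (see the account in \cite{Peng2}). Peng \cite{Peng} reduced $[0,1]^\omega/c_0$ to conjugacy of $C^\infty$-diffeomorphisms in every dimension at least $2$, which rules out classification by countable structures. He then did the same for minimal homeomorphisms of the torus \cite{Peng2}.

These results leave the exact complexity undetermined. The evident upper bound is $E_{G_\infty}$, and we show that it is attained.

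\begin{theorem}\label{main}
Let $M$ be a smooth manifold of dimension at least $2$ and let $0\leq r\leq\infty$. Then the topological conjugacy relation of $C^r$-diffeomorphisms on $M$ is Borel bireducible with $E_{G_\infty}$.
\end{theorem}

The diffeomorphisms in our reduction are time-one maps of $C^\infty$ flows supported in a coordinate cube. They can be taken arbitrarily $C^\infty$-close to the identity, and each of their orbits converges to a fixed point. As far as we know, the theorem is new in every dimension, even for $r=0$.

Conjugacy of homeomorphisms of the interval is classifiable by countable structures \cite{Hjorth}, and so is conjugacy on the circle (see \cite{Peng}). Hence the restriction on the dimension is sharp.

\begin{corollary}
Let $M$ be a compact connected smooth manifold of dimension $d\geq1$. Topological conjugacy of diffeomorphisms on $M$ is Borel bireducible with $E_{G_\infty}$ if and only if $d\geq2$.
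\end{corollary}

Homeomorphism of compacta of bounded dimension was studied by Chang and Gao \cite{CG} and by Dud\'ak and Vejnar \cite{DV}, who showed that various such classes are not classifiable by countable structures. Our construction gives the exact complexity here as well, and strengthens Zielinski's theorem \cite{Zielinski}.

\begin{theorem}\label{continua}
The homeomorphism relation of one-dimensional continua in $\R^2$ is Borel bireducible with $E_{G_\infty}$.
\end{theorem}

Here is the idea of the proof. Let $G$ act on a compact space $Z$. We place countably many points $a_v$ in the plane and attach an element $p_v\in G$ to each of them. This is done so that every $g\in G$ is imitated by a homeomorphism of the plane, which permutes the points and multiplies their labels by $g$ up to an error that tends to the identity. A point $\zeta\in Z$ is then coded by hanging a thin marker from each $a_v$, whose lower end records a coordinate of $p_v^{-1}\zeta$. A Baire category argument recovers the orbit of $\zeta$ from the picture.

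The use of infinitely many small supports as markers follows \cite{FG,Peng}. The device of recording a sequence modulo $c_0$ by the heights of markers, measured against a dense family of reference markers, is Peng's \cite{Peng}. The arrangement of the points $a_v$ is modelled on the hairy arcs of Aarts and Oversteegen \cite{AO}, although we use no result about them, and Lemma \ref{shift} is a form of the Eilenberg--Mazur swindle. The new ingredients are the $G$-labelled order of Section \ref{order} and its lifting property, Theorem \ref{lift}.

\section{Preliminaries}

Manifolds are second countable and may have boundary. Spaces of diffeomorphisms carry the compact-open $C^r$ topology, and $\|\cdot\|$ is the supremum norm. For a family indexed by a countable set, $\xi_v\to\xi$ means that each neighborhood of $\xi$ contains $\xi_v$ for all but finitely many $v$.

\begin{fact}[\cite{Zielinski}]\label{ziel}
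Let $Q$ be the Hilbert cube and $\mathcal K(Q)$ the compact space of its compact subsets. The homeomorphism relation on $\mathcal K(Q)$ and the orbit equivalence relation of the continuous action of $\Homeo(Q)$ on $\mathcal K(Q)$ are both Borel bireducible with $E_{G_\infty}$.
\end{fact}

The reduction of the first relation to the second is due to Kechris and Solecki. We also need a standard open mapping argument.

\begin{lemma}\label{onto}
Let $\pi:H\to G$ be a continuous homomorphism of Polish groups with dense image. If $\overline{\pi(\mathcal N)}$ has nonempty interior for every neighborhood $\mathcal N$ of $1$ in $H$, then $\pi$ is onto.
\end{lemma}

\begin{proof}
Suppose that $\pi(H)$ is covered by closed sets $F_n$, $n\in\omega$. Some $\pi^{-1}(F_n)$ contains a translate $a\mathcal N$ of a neighborhood of $1$, and then $F_n\supset\pi(a)\overline{\pi(\mathcal N)}$ has nonempty interior. So the analytic subgroup $\pi(H)$ is nonmeager. By Pettis' theorem \cite[Theorem 9.9]{Kechris} it is open, hence closed, hence equal to $G$.
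\end{proof}

We write $A+B$ and $\sum_iA_i$ for ordered sums of linear orders. The \textbf{shuffle} of a countable family $(A_i)$ is the sum $\sum_{r\in\Q}A_{i(r)}$, where each index $i$ is used on a dense set of rationals. By back and forth, any two such indexings of $\Q$ differ by an order automorphism of $\Q$. In particular, the part of a shuffle to the left of a summand is again a shuffle of the same family, and so is the part to the right.

Until the end of Section \ref{order}, fix a Polish group $G$, a compatible left-invariant metric $d_G$ on $G$, and a countable dense subgroup $\Gamma$.

\section{A linear order labelled by a Polish group}\label{order}

\subsection{Tents}
A \textbf{labelled order} is a countable linear order in which each point $v$ has a \textbf{position} $p_v\in\Gamma$, a \textbf{height} $t_v\in\Q_{>0}$ and a \textbf{color} $c_v\in\{1,2,\dots\}$. The symbol $\cong$ denotes isomorphism preserving the order and all three labels. On $\Gamma\times\Q_{>0}$ put
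$$
(q,s)\preceq(p,t)\iff d_G(p,q)\leq\log(t/s).
$$
This is a partial order. It is invariant under $(p,t)\mapsto(\gamma p,\kappa t)$ for $\gamma\in\Gamma$ and $\kappa\in\Q_{>0}$.

For all $(p,t)\in\Gamma\times\Q_{>0}$ we define labelled orders $T(p,t)$, $U(p,t)$, $D(p,t)$ and $S(p,t)$ simultaneously. A \textbf{filling} at $(p,t)$ is either a single point with position $p$, height $t$ and any color, or one of the orders $T(q,s)$ with $(q,s)\preceq(p,t)$. The rules are as follows.
\begin{enumerate}
\item $T(p,t)=U(p,t)+S(p,t)+D(p,t)$.
\item $U(p,t)$ is the sum of the orders $S(p,s)$ over all rational $s\in(0,t)$, with $s$ increasing. $D(p,t)$ is the same sum with $s$ decreasing.
\item $S(p,t)$ is the shuffle of the \textbf{valleys} $D(p,t)+X+U(p,t)$, where $X$ ranges over the fillings at $(p,t)$.
\end{enumerate}

These rules refer to each other, and we interpret them in the following way. Fix an indexing by $\Q$ for each shuffle. Starting from any of the symbols, grow a rooted tree whose nodes are marked by symbols, valleys or single points. The children of a node are its summands, in the stated order, and the single points are the leaves. The order named by the root is the set of leaves, ordered lexicographically. Infinite branches contribute nothing. The orders obtained are countable and nonempty, and they satisfy (1)--(3). The \textbf{depth} of a point is its distance from the root.

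A \textbf{tent} is a labelled order isomorphic to some $T(p,t)$.

\begin{lemma}\label{basic}
\begin{enumerate}
\item[(a)] Every point $v$ of $T(p,t)$, $U(p,t)$, $D(p,t)$ or $S(p,t)$ satisfies $(p_v,t_v)\preceq(p,t)$.
\item[(b)] Every tent is a dense order without endpoints. For each $\delta>0$ it has nonempty initial and final segments in which all heights are at most $\delta$.
\item[(c)] If all positions in $T(p,t)$ are multiplied on the left by $\gamma\in\Gamma$ and all heights are multiplied by $\kappa\in\Q_{>0}$, the result is isomorphic to $T(\gamma p,\kappa t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The parameters are $\preceq$-nonincreasing along each path in the tree.

(b) The orders $S$, $U$, $D$ are sums of nonempty orders over index sets without endpoints. So they have no endpoints, and neither do valleys and tents. Two distinct leaves lie in different summands of their last common ancestor. At most one of these summands is a single point, so the other contains a point between the two leaves. Finally, for $s<t$ the order $T(p,t)$ begins with $U(p,s)$ and ends with $D(p,s)$, and we apply (a).

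(c) The relabelling carries the fillings at each $(q,s)$ bijectively onto the fillings at $(\gamma q,\kappa s)$. Using the uniqueness of shuffles, we can therefore match the two trees level by level.
\end{proof}

We now look at ways of cutting a tent into smaller tents. For $s<t$, let $D(p,t,s)$ be the sum of the orders $S(p,r)$ with $t>r>s$, with $r$ decreasing. Thus
\begin{equation}\label{split}
D(p,t)=D(p,t,s)+S(p,s)+D(p,s).
\end{equation}
Suppose that a labelled order $W$ satisfies
\begin{equation}\label{insert}
S(p,s)\cong S(p,s)+D(p,s)+W+U(p,s)+S(p,s).
\end{equation}
By (3), every filling at $(p,s)$ does. Substitute \eqref{insert} in \eqref{split} and regroup, using \eqref{split} and (1). This gives
\begin{equation}\label{ramp}
D(p,t)\cong D(p,t)+W+T(p,s).
\end{equation}
Symmetrically, $U(p,t)\cong T(p,s)+W+U(p,t)$.

\begin{lemma}\label{isolate}
Let $F$ be a finite subset of a tent. The tent can be partitioned into finitely many convex sets, each a single point or a tent, so that every point of $F$ is one of these sets.
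\end{lemma}

\begin{proof}
By repeating the procedure on the pieces, it suffices to treat $F=\{v\}$. We prove four statements together, by induction on the depth of $v$. In each of them $W$ is some finite sum of single points and tents, and the isomorphism sends $v$ to a one-point summand of $W$.
\begin{itemize}
\item If $v\in S(p,t)$, then $S(p,t)\cong S(p,t)+D(p,t)+W+U(p,t)+S(p,t)$.
\item If $v\in D(p,t)$, then $D(p,t)\cong D(p,t)+W$.
\item If $v\in U(p,t)$, then $U(p,t)\cong W+U(p,t)$.
\item If $v\in T(p,t)$, then $T(p,t)\cong W$.
\end{itemize}
If $v\in S(p,t)$, then $v$ lies in a valley $D(p,t)+X+U(p,t)$, with a copy of $S(p,t)$ on each side. Either $X=\{v\}$, or the induction hypothesis applies to the summand of the valley that contains $v$. In all cases the valley takes the form $D(p,t)+W+U(p,t)$.

If $v\in D(p,t)$, then $v$ lies in a summand $S(p,s)$. The induction hypothesis gives \eqref{insert}, and \eqref{ramp} gives the claim. The case of $U(p,t)$ is symmetric.

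If $v\in T(p,t)$, apply the induction hypothesis to the summand in (1) that contains $v$. We get one of $W+T(p,t)$, $T(p,t)+W+T(p,t)$ and $T(p,t)+W$.
\end{proof}

The next lemma is the key step. It translates all positions in a tent while changing the heights only slightly. For $k\in\Z$ let $m_k=|k|$ if $k$ is even and $m_k=|k|+2$ if $k$ is odd. Note that $|m_{k+1}-m_k|\leq3$.

\begin{lemma}\label{shift}
Let $\gamma\in\Gamma$, and let $\kappa>1$ be a rational with $\log\kappa\geq d_G(p,\gamma p)$. Then there are a color-preserving order automorphism $\sigma$ of $T(p,t)$ and a decomposition $T(p,t)=\sum_{k\in\Z}A_k$ into tents such that
$$
p_{\sigma v}=\gamma p_v,\qquad t_{\sigma v}=\kappa^{m_k-m_{k+1}}t_v\qquad(v\in A_k),
$$
and the maximal height in $A_k$ is $t\kappa^{-m_k}$.
\end{lemma}

\begin{proof}
Let $q\in\Gamma$ satisfy $d_G(p,q)\leq\log\kappa$. Put $s_n=t\kappa^{-2n}$ for $n\geq1$. Then $X_n=T(q,s_n/\kappa)$ is a filling at $(p,s_n)$. Since $s_n\to0$, we have
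$$
D(p,t)=D(p,t,s_1)+S(p,s_1)+D(p,s_1,s_2)+S(p,s_2)+\cdots.
$$
Apply \eqref{insert} with $W=X_n$ to every $S(p,s_n)$. By \eqref{split}, what precedes $X_1$ is $D(p,t)$. What lies between $X_n$ and $X_{n+1}$ is
$$
U(p,s_n)+S(p,s_n)+D(p,s_n,s_{n+1})+S(p,s_{n+1})+D(p,s_{n+1})=T(p,s_n).
$$
Hence $D(p,t)\cong D(p,t)+X_1+T(p,s_1)+X_2+T(p,s_2)+\cdots$. Treating $U(p,t)$ symmetrically, we obtain
\begin{equation}\label{alt}
T(p,t)\cong\sum_{k\in\Z}T(q_k,t\kappa^{-m_k}),\qquad
q_k=\begin{cases}p,&k\text{ even},\\ q,&k\text{ odd}.\end{cases}
\end{equation}

By left invariance, $d_G(p,\gamma^{-1}p)=d_G(p,\gamma p)$. Let $\sum_kA_k$ be the decomposition \eqref{alt} for $q=\gamma^{-1}p$, and let $\sum_kB_k$ be the one for $q=\gamma p$. For every $k$, even or odd, the position parameter of $B_{k+1}$ is $\gamma$ times that of $A_k$. Lemma \ref{basic}(c) gives an order isomorphism $A_k\to B_{k+1}$ with the required effect on labels. Let $\sigma$ be the union of these maps.
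\end{proof}

\subsection{Placing the order in the plane}
From now on $L=T(1_G,\frac12)$. By Lemma \ref{basic}(b), we can index the closures of the gaps of the middle-thirds Cantor set in $[-1,1]$ by $L$, preserving the order. Write them as
$$
J_v=[x_v-2r_v,\,x_v+2r_v],\qquad v\in L.
$$
They are pairwise disjoint, their union is dense in $[-1,1]$, $r_v\leq\frac16$, and $r_v\to0$. Put
$$
a_v=(x_v,t_v)\in[-1,1]\times(0,\tfrac12].
$$
For a nonempty convex set $A\subset L$ without endpoints, let $\langle A\rangle$ be the open interval $(\inf_{v\in A}x_v,\sup_{v\in A}x_v)$. It contains $J_v$ if $v\in A$ and misses $J_v$ otherwise.

Let $\Lambda$ be the compact set of accumulation points of $\{a_v:v\in L\}$. Each $a_v$ is isolated, so $a_v\notin\Lambda$.

\begin{lemma}\label{generic}
\begin{enumerate}
\item[(a)] For every color $j$, each point of $\Lambda$ is a limit of points $a_v$ with $c_v=j$.
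\item[(b)] There are a comeager set $\Lambda_0\subset\Lambda$ and a map $P:\Lambda_0\to G$ such that $p_{v_n}\to P(z)$ whenever $a_{v_n}\to z\in\Lambda_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a node of the tree of $L$ marked $S(p,t)$. Its leaves form a convex set $A=\sum_{r\in\Q}N_r$, where the $N_r$ are valleys. If $x$ is the right endpoint of some $\langle N_r\rangle$, we call the point $z=(x,t)$ \textbf{regular}.

Since the union of the $J_v$ is dense, every neighborhood of $x$ contains $\langle N_{r'}\rangle$ for all $r'>r$ close enough to $r$. Among these valleys are ones filled by a single point of height $t$ and of any prescribed color. So $z\in\Lambda$, and (a) holds at $z$. Moreover $x\in\langle A\rangle$. Thus if $a_{v_n}\to z$, then eventually $v_n\in A$, and Lemma \ref{basic}(a) gives
\begin{equation}\label{conv}
d_G(p_{v_n},p)\leq\log(t/t_{v_n})\to0.
\end{equation}

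We claim that the regular points are dense in $\Lambda$. Each $v\in L$ is the filling of a unique valley $N(v)$, its parent in the tree, and $v\mapsto N(v)$ is injective. The distance from $a_v$ to a regular point is at most the length of $\langle N(v)\rangle$. Given $\varepsilon>0$, choose a finite $F\subset L$ such that every subinterval of $[-1,1]$ of length $\varepsilon$ meets some $J_u$ with $u\in F$. Each $u$ has finite depth, so it belongs to only finitely many valleys of the tree. Hence $\langle N(v)\rangle$ has length at least $\varepsilon$ for only finitely many $v$. This proves the claim, and (a) follows.

For (b), fix a complete compatible metric on $G$, not necessarily left-invariant. Let $\Lambda^n$ be the set of $z\in\Lambda$ having a neighborhood $V$ in the plane such that $\{p_v:a_v\in V\}$ has diameter less than $1/n$ in this metric. This set is open in $\Lambda$, and by \eqref{conv} it contains the regular points. Take $\Lambda_0=\bigcap_n\Lambda^n$ and define $P$ by completeness.
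\end{proof}

Let $\Aut(L)$ be the Polish group of color-preserving order automorphisms of $L$, with pointwise convergence. Its elements need not preserve positions or heights. Each $\sigma\in\Aut(L)$ induces an increasing homeomorphism $\phi_\sigma$ of $[-1,1]$ that maps every $J_v$ affinely onto $J_{\sigma v}$. The map $\sigma\mapsto\phi_\sigma$ is a continuous homomorphism.

\begin{theorem}\label{lift}
For every $g\in G$ there are $\sigma\in\Aut(L)$, a map $e:L\to G$ with $e(v)\to1$, and a homeomorphism $h$ of $[-1,1]^2$ such that
\begin{enumerate}
\item[(i)] $g\,p_v=p_{\sigma v}\,e(v)$ for all $v\in L$;
\item[(ii)] $h(x,y)=(\phi_\sigma(x),\psi_x(y))$, where each $\psi_x$ is an increasing homeomorphism of $[-1,1]$ that is the identity on $[-1,0]$;
\item[(iii)] $h(a_v)=a_{\sigma v}$ for all $v\in L$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $c_0(L,G)$ be the group of maps $e:L\to G$ with $e(v)\to1$, with uniform convergence. It is a closed subgroup of the Polish group of continuous maps from the one-point compactification of the discrete set $L$ to $G$. The group $\Aut(L)$ acts on it continuously, and the product
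$$
(\sigma',e')(\sigma,e)=\bigl(\sigma'\sigma,\ (e'\circ\sigma)\,e\bigr)
$$
defines a Polish group $\Aut(L)\ltimes c_0(L,G)$. Conditions (i)--(iii) are closed, and they are preserved by products and inverses. So the quadruples $(g,\sigma,e,h)$ satisfying them form a closed subgroup
$$
H\leq G\times\bigl(\Aut(L)\ltimes c_0(L,G)\bigr)\times\Homeo([-1,1]^2).
$$
We must show that the projection $\pi:H\to G$ is onto.

\textbf{Lifting an element $\gamma\in\Gamma$.} Take a partition of $L$ into a finite set $F$ and finitely many convex tents $T_i\cong T(q_i,s_i)$. Take a rational $\kappa>1$ with
\begin{equation}\label{kappa}
\log\kappa\geq d_G(q_i,\gamma q_i)\quad\text{for all }i.
\end{equation}
Let $\sigma$ be the identity on $F$, and the automorphism of Lemma \ref{shift} on each $T_i$. Then (i) holds for $g=\gamma$, with $e(v)=p_v^{-1}\gamma p_v$ on $F$ and $e(v)=1$ elsewhere.

Let $\mathcal A$ be the family of all the tents $A_k$ that Lemma \ref{shift} produces in the various $T_i$. On $A\in\mathcal A$, the map $\sigma$ multiplies heights by a constant $\kappa_A\in[\kappa^{-3},\kappa^3]$. Let $s_A$ be the maximal height in $A$. Then $s_A\to0$ as $A$ runs through $\mathcal A$. Both $s_A$ and $\kappa_As_A$ are heights of points of $L$, so they are at most $\frac12$.

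By Lemma \ref{basic}(b), for each $n\geq0$ there is a continuous $\chi_n:[-1,1]\to[0,1]$ that vanishes outside $\langle A\rangle$ and equals $1$ at $x_v$ whenever $v\in A$ and $t_v>2^{-n-1}s_A$. The continuous function $\omega_A=s_A\sum_n2^{-n-1}\chi_n$ vanishes outside $\langle A\rangle$ and satisfies
$$
0\leq\omega_A\leq s_A,\qquad\omega_A(x_v)\geq t_v\quad(v\in A).
$$
If $\omega_A(x)>0$, let $\psi_x$ be the piecewise affine map that sends the nodes $-1$, $0$, $\omega_A(x)$, $1$ to $-1$, $0$, $\kappa_A\omega_A(x)$, $1$. For all remaining $x$ let $\psi_x=\id$. The intervals $\langle A\rangle$ are disjoint, and on $\langle A\rangle$ we have
$$
\|\psi_x-\id\|=|\kappa_A-1|\,\omega_A(x)\leq(\kappa^3-1)s_A.
$$
Since each $\omega_A$ is continuous and $s_A\to0$, the map $x\mapsto\psi_x$ is continuous. So (ii) defines a homeomorphism $h$. For $v\in A$ we have $\psi_{x_v}(t_v)=\kappa_At_v=t_{\sigma v}$, and for $v\in F$ we have $\psi_{x_v}=\id$. Thus (iii) holds and $(\gamma,\sigma,e,h)\in H$. Using the trivial partition and a large $\kappa$, we see that $\Gamma\subset\pi(H)$.

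\textbf{Small elements have small lifts.} Let $\mathcal N$ be a neighborhood of $1$ in $H$. There are a finite $F_0\subset L$, a neighborhood $V$ of $1$ in $G$ and $\varepsilon>0$ such that $\mathcal N$ contains every element of $H$ with
$$
g\in V,\qquad\sigma|_{F_0}=\id,\qquad e(L)\subset V,\qquad\sup_x\|\psi_x-\id\|<\varepsilon.
$$
By Lemma \ref{isolate}, fix a partition as above with $F\supset F_0$. Fix a rational $\kappa>1$ with $\kappa^3-1<\varepsilon$. Every $\gamma\in\Gamma$ close enough to $1$ satisfies \eqref{kappa}, lies in $V$, and has $p_v^{-1}\gamma p_v\in V$ for all $v\in F$, since these are finitely many conditions. The lift of such a $\gamma$ constructed above lies in $\mathcal N$. Hence $\overline{\pi(\mathcal N)}$ is a neighborhood of $1$, and Lemma \ref{onto} applies.
\end{proof}

\section{Auxiliary functions}\label{aux}

Fix $d\geq2$ and let $K=[-1,1]^{d-1}$. We write points of $\R^d$ as $(x,u)$, where $u=(y,w)$ and $w\in\R^{d-2}$. We identify $\R^2$ with $\R^2\times\{0\}$.

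\textbf{Lens fields.} Let $\theta(s)=e^{-1/s}$ for $s>0$ and $\theta(s)=0$ for $s\leq0$. Given an interval $I=[x_0-r,x_0+r]$, a smooth function $\rho:K\to[0,r)$ and $\varepsilon>0$, consider the vector field
\begin{equation}\label{field}
Y=\varepsilon\,\theta\bigl(\rho(u)^2-(x-x_0)^2\bigr)\,\partial_x
\end{equation}
on $I\times K$. It is nonzero exactly on $O=\{|x-x_0|<\rho(u)\}$. Each horizontal chord of $O$ is a single orbit of its flow.

\begin{lemma}\label{lens}
Let $Y$ and $Y'$ be two such fields, with data $(I,\rho,\varepsilon)$ and $(I',\rho',\varepsilon')$. Let $\Psi$ be a homeomorphism of $K$ that maps $\{\rho>0\}$ onto $\{\rho'>0\}$. Then the two flows are conjugate by a homeomorphism
$$
I\times K\to I'\times K,\qquad(x,u)\mapsto(\eta_u(x),\Psi(u)),
$$
where each $\eta_u$ is increasing, and $\eta_u$ is affine whenever $\rho(u)=0$.
\end{lemma}

\begin{proof}
Denote the flows by $f^\tau$ and $f'^\tau$. When $\rho(u)>0$, send $f^\tau(x_0,u)$ to $f'^\tau(x_0',\Psi(u))$ for all $\tau\in\R$. For every $u$, map the intervals $[x_0-r,x_0-\rho(u)]$ and $[x_0+\rho(u),x_0+r]$ by increasing affine maps onto the corresponding intervals over $\Psi(u)$. Each $\eta_u$ is an increasing homeomorphism $I\to I'$, and we obtain a bijection that conjugates the flows.

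This bijection is continuous on the open set $O$, because $(\tau,u)\mapsto f^\tau(x_0,u)$ is a homeomorphism of $\R\times\{\rho>0\}$ onto $O$. It is also continuous on the open set $\{|x-x_0|>\rho(u)\}$. So if $u_n\to u$, then $\eta_{u_n}(x)\to\eta_u(x)$ for all but at most two values of $x$. Since these maps are increasing homeomorphisms onto $I'$, the convergence is uniform. Thus the bijection is continuous, and by compactness it is a homeomorphism.
\end{proof}

\textbf{Triangular maps.} Call a map of $[-1,1]^d$ \textbf{triangular} if it has the form $(x,u)\mapsto(\phi(x),\Theta_x(u))$, where $\phi$ is an increasing homeomorphism of $[-1,1]$ and $\Theta_x$ is a product of $d-1$ increasing homeomorphisms of $[-1,1]$ depending continuously on $x$. A triangular map is a continuous bijection, hence a homeomorphism.

\begin{lemma}\label{extend}
Every triangular map $\Phi$ extends to a homeomorphism of $[-2,2]^d$ that is the identity on the boundary.
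\end{lemma}

\begin{proof}
The maps $\Phi_s=(1-s)\Phi+s\,\id$, $0\leq s\leq1$, are triangular. For $z$ in the boundary of $[-1,1]^d$, send $(1+s)z$ to $(1+s)\Phi_s(z)$.
\end{proof}

\section{Topological conjugacy of diffeomorphisms on $M$}\label{reduction}

We prove the following precise form of the lower bound.

\begin{theorem}\label{precise}
Let a Polish group $G$ act continuously on a compact metrizable space $Z$, and let $M$ be a smooth manifold of dimension $d\geq2$. There is a continuous map $\zeta\mapsto Y^\zeta$ from $Z$ to the $C^\infty$ vector fields on $M$ supported in a fixed coordinate cube, with time-one maps $f_\zeta$, such that the following are equivalent:
\begin{enumerate}
\item $\zeta'\in G\zeta$;
\item the flows of $Y^\zeta$ and $Y^{\zeta'}$ are topologically conjugate;
\item $f_\zeta$ and $f_{\zeta'}$ are topologically conjugate;
\item some homeomorphism of $M$ maps the fixed point set of $f_\zeta$ onto that of $f_{\zeta'}$.
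\end{enumerate}
The fields can be chosen in any given $C^\infty$-neighborhood of zero.
\end{theorem}

We work in a chart of $M$ that contains $[-2,2]^d$, and we use the order $L$ associated with $G$.

Choose a compatible metric $d_Z\leq\frac12$ on $Z$. Let $\lambda_1,\lambda_2,\dots$ list the constant functions with rational values in $[\frac14,\frac34]$, together with the functions $\frac14+d_Z(\cdot,\xi)$ for $\xi$ in a countable dense subset of $Z$. The maps $\lambda_j:Z\to[\frac14,\frac34]$ are $1$-Lipschitz and separate points. For $\zeta\in Z$ and $v\in L$ put
$$
\ell_v^\zeta=\lambda_{c_v}(p_v^{-1}\zeta).
$$
With $j=c_v$, define numbers $y_i=y_i(v,\zeta)$ by
$$
y_i=-\ell_v^\zeta+\frac{i\,r_v}{j+1}\quad(0\leq i\leq j+1),\qquad y_{j+2}=t_v,\qquad y_{j+3}=t_v+r_v.
$$
Then
$$
-\tfrac34\leq y_0<\dots<y_{j+1}\leq-\tfrac1{12}<0<y_{j+2}<y_{j+3}\leq\tfrac23.
$$
Let
$$
\rho_v^\zeta(y,w)=r_v\sum_{i=0}^{j+2}\theta\bigl((y-y_i)(y_{i+1}-y)\bigr)\prod_{l=1}^{d-2}\theta(r_v^2-w_l^2).
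$$
At most one summand is nonzero at any point, so $\rho_v^\zeta<r_v$. Let $Y_v^\zeta$ be the field \eqref{field} given by $I_v=[x_v-r_v,x_v+r_v]$, the function $\rho_v^\zeta$ and a constant $\varepsilon_v$. Its support lies in the interior of $I_v\times K$, and we extend it by zero. Set
$$
Y^\zeta=\sum_{v\in L}Y_v^\zeta.
$$

\begin{lemma}\label{smooth}
The constants $\varepsilon_v>0$ can be chosen, independently of $\zeta$, so that $\zeta\mapsto Y^\zeta$ is a continuous map into any given $C^\infty$-neighborhood of zero.
\end{lemma}

\begin{proof}
The field $Y_v^\zeta$ depends on $\zeta$ only through $\ell=\ell_v^\zeta\in[\frac14,\frac34]$, and it is jointly smooth in $(\ell,x,u)$. Enumerate $L$ as $v_1,v_2,\dots$, and choose $\varepsilon_{v_n}$ so that the $C^n$ norm of the $n$th field is at most $2^{-n}$ for all $\ell$. The series then converges in every $C^k$ norm, uniformly in $\zeta$, and each of its terms is continuous in $\zeta$. Finally, multiply all the $\varepsilon_v$ by one small constant.
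\end{proof}

Let $O^\zeta=\{Y^\zeta\neq0\}$. This is exactly the set of points moved by $f_\zeta$. Its connected components are the \textbf{lenses}
$$
O^\zeta_{v,i}=\{(x,y,w):|x-x_v|<\rho_v^\zeta(y,w),\ y_i<y<y_{i+1}\},\qquad0\leq i\leq c_v+2.
$$
The boundaries of two distinct lenses meet only when the lenses are $O^\zeta_{v,i-1}$ and $O^\zeta_{v,i}$ for some $v$ and $i$. In that case the intersection is the \textbf{joint}
$$
Q^\zeta_{v,i}=\{x_v\}\times\{y_i\}\times[-r_v,r_v]^{d-2},\qquad1\leq i\leq c_v+2.
$$
So each $v$ contributes a vertical chain of $c_v+3$ lenses. The center of its highest joint is $a_v$. We denote the center of its lowest joint by $b_v^\zeta$; it is within $r_v$ of $(x_v,-\ell_v^\zeta)$.

\begin{lemma}\label{forward}
If $\zeta'\in G\zeta$, then the flows of $Y^\zeta$ and $Y^{\zeta'}$ are conjugate by a homeomorphism $\Phi$ of $M$ supported in $[-2,2]^d$. If $d=2$, then $\Phi$ preserves the segment $[-1,1]\times\{0\}$.
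\end{lemma}

\begin{proof}
Let $\zeta'=g\zeta$, and take $\sigma$, $e$, $h$ and $\psi_x$ from Theorem \ref{lift}. By (i), we have $p_{\sigma v}^{-1}\zeta'=e(v)\,p_v^{-1}\zeta$. Also $c_{\sigma v}=c_v$. Since $Z$ is compact and $e(v)\to1$,
\begin{equation}\label{c0}
|\ell_{\sigma v}^{\zeta'}-\ell_v^\zeta|\leq\sup_{\xi\in Z}d_Z(e(v)\xi,\xi)\to0.
\end{equation}

Write $y_i=y_i(v,\zeta)$ and $y_i'=y_i(\sigma v,\zeta')$. We claim that
\begin{equation}\label{nodes}
\max_i|\psi_{x_v}(y_i)-y_i'|\to0
\end{equation}
as $v$ runs through $L$. For $i\leq c_v+1$ we have $\psi_{x_v}(y_i)=y_i$, and the difference is at most $|\ell_{\sigma v}^{\zeta'}-\ell_v^\zeta|+r_v+r_{\sigma v}$, so \eqref{c0} applies. For $i=c_v+2$ the difference is zero by (iii). For $i=c_v+3$ the claim follows from the preceding case and the uniform continuity of $h$.

Let $\mu_v$ be the piecewise affine homeomorphism of $[-1,1]$ that fixes the nodes $-1,0,1$ and sends each node $\psi_{x_v}(y_i)$ to $y_i'$. Let $\beta_v$ be the one that fixes $\pm1$ and sends $\pm r_v$ to $\pm r_{\sigma v}$. By \eqref{nodes}, $\|\mu_v-\id\|\to0$, and clearly $\|\beta_v-\id\|\to0$. The homeomorphism
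$$
\Psi_v(y,w)=\bigl(\mu_v(\psi_{x_v}(y)),\beta_v(w_1),\dots,\beta_v(w_{d-2})\bigr)
$$
of $K$ maps $\{\rho_v^\zeta>0\}$ onto $\{\rho_{\sigma v}^{\zeta'}>0\}$.

Put $\Theta^0_x(y,w)=(\psi_x(y),w)$. Choose a continuous $\chi_v:J_v\to[0,1]$ that equals $1$ on $I_v$ and $0$ at the endpoints of $J_v$. Define
$$
\Theta_x=\begin{cases}\chi_v(x)\Psi_v+(1-\chi_v(x))\Theta_x^0,&x\in J_v,\\ \Theta^0_x,&x\notin\bigcup_vJ_v.\end{cases}
$$
Each $\Theta_x$ is a product of increasing homeomorphisms. Since $h$ is uniformly continuous and $r_v\to0$, we have $\sup_{x\in J_v}\|\Theta_x-\Theta_x^0\|\to0$. Hence $\Theta_x$ depends continuously on $x$, and
$$
\Phi_1(x,u)=(\phi_\sigma(x),\Theta_x(u))
$$
is triangular. By Lemma \ref{extend}, it extends to a homeomorphism of $M$ supported in $[-2,2]^d$.

On $I_v\times K$, the map $\Phi_1$ is the product of the increasing affine map $I_v\to I_{\sigma v}$ and $\Psi_v$. Replace it there by the conjugacy from the flow of $Y_v^\zeta$ to the flow of $Y_{\sigma v}^{\zeta'}$ that Lemma \ref{lens} gives for $\Psi_v$. The two maps have the same image. They agree on the boundary of $I_v\times K$, because $\rho_v^\zeta$ vanishes on $\partial K$. They differ by at most $2r_{\sigma v}$, which tends to $0$. Making all these replacements therefore gives a continuous bijection $\Phi$ supported in $[-2,2]^d$, which is a homeomorphism.

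The map $\Phi$ conjugates the flows on the boxes $I_v\times K$, and both flows are trivial off these boxes. The last assertion holds because $\psi_x(0)=\mu_v(0)=0$.
\end{proof}

For the converse, let $B^\zeta$ be the closure of the union of the boundaries of all the lenses of $\zeta$. This is a compact set containing $\Lambda$.

\begin{lemma}\label{backward}
Suppose that a homeomorphism $\Phi:B^\zeta\to B^{\zeta'}$ maps the family of lens boundaries of $\zeta$ onto the family of lens boundaries of $\zeta'$. Then $\zeta'\in G\zeta$.
\end{lemma}

\begin{proof}
The map $\Phi$ preserves the intersection pattern of the lens boundaries, so it sends chains to chains of the same length. We obtain a color-preserving permutation $\sigma$ of $L$ such that $\Phi$ maps the joints of the chain $v$ onto the joints of the chain $\sigma v$, either in the same order or in the reverse order.

Since $c_v\geq1$, the diameter of the union of the two lowest joints of the chain $v$ is at most $2\sqrt d\,r_v$. The two highest joints of any chain are at distance at least $\frac1{12}$. As $\Phi$ is uniformly continuous, only finitely many chains are reversed. The diameters of the joints tend to $0$, so
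\begin{equation}\label{track}
|\Phi(a_v)-a_{\sigma v}|\to0,\qquad|\Phi(b_v^\zeta)-b_{\sigma v}^{\zeta'}|\to0.
\end{equation}
In particular $\Phi$ restricts to a homeomorphism of $\Lambda$ onto itself.

By Lemma \ref{generic}(b) and the Baire category theorem, there is $z\in\Lambda_0$ with $\Phi(z)\in\Lambda_0$. Let $x$ and $x'$ be the first coordinates of $z$ and $\Phi(z)$. Let $g=P(z)$ and $g'=P(\Phi(z))$.

Fix a color $j$. By Lemma \ref{generic}(a), there are distinct $v_n$ of color $j$ with $a_{v_n}\to z$. By \eqref{track}, $a_{\sigma v_n}\to\Phi(z)$. Hence $p_{v_n}\to g$ and $p_{\sigma v_n}\to g'$, and so
$$
b_{v_n}^\zeta\to\bigl(x,-\lambda_j(g^{-1}\zeta)\bigr),\qquad b_{\sigma v_n}^{\zeta'}\to\bigl(x',-\lambda_j(g'^{-1}\zeta')\bigr).
$$
Using \eqref{track} again, we get
\begin{equation}\label{read}
\Phi\bigl(x,-\lambda_j(g^{-1}\zeta)\bigr)=\bigl(x',-\lambda_j(g'^{-1}\zeta')\bigr)\quad\text{for every }j.
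\end{equation}
Applied to the constant functions $\lambda_j$, this shows that $\Phi(x,-s)=(x',-s)$ for all rational $s\in[\frac14,\frac34]$. By continuity the same holds for all $s\in[\frac14,\frac34]$. Now \eqref{read} gives $\lambda_j(g^{-1}\zeta)=\lambda_j(g'^{-1}\zeta')$ for every $j$. The $\lambda_j$ separate points, so $g^{-1}\zeta=g'^{-1}\zeta'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{precise}]
Lemma \ref{smooth} gives continuity and smallness. Lemma \ref{forward} gives $(1)\Rightarrow(2)$, and $(2)\Rightarrow(3)\Rightarrow(4)$ is clear. A homeomorphism as in (4) maps $O^\zeta$ onto $O^{\zeta'}$. It therefore maps lenses onto lenses and $B^\zeta$ onto $B^{\zeta'}$, and Lemma \ref{backward} gives (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{precise} to the action of $\Homeo(Q)$ on $\mathcal K(Q)$. The map $\zeta\mapsto f_\zeta$ is continuous in the $C^\infty$ topology. By Fact \ref{ziel}, $E_{G_\infty}$ reduces to topological conjugacy of $C^r$-diffeomorphisms for every $r$.

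Conversely, the inclusion of the $C^r$-diffeomorphisms in $\Homeo(M)$ is continuous. It reduces topological conjugacy to the orbit equivalence relation of the Polish group $\Homeo(M)$ acting on itself by conjugation, and this relation reduces to $E_{G_\infty}$.
\end{proof}

\section{Continua in the plane}

\begin{proof}[Proof of Theorem \ref{continua}]
The upper bound is part of Fact \ref{ziel}. For the lower bound, use the construction of Section \ref{reduction} with $M=\R^2$, for the action of $\Homeo(Q)$ on $\mathcal K(Q)$. Let $R=[-1,1]\times\{0\}$, and put
$$
C^\zeta=\overline{O^\zeta}\cup R,\qquad X^\zeta=C^\zeta\setminus O^\zeta.
$$
We use the following observation. If a point is a limit of points from some family of lenses and belongs to none of these lenses, then it is a limit of points of their boundaries. It follows that $X^\zeta=B^\zeta\cup(R\setminus O^\zeta)$. Thus $X^\zeta$ is the closure of a countable union of compact sets that depend continuously on $\zeta$, so $\zeta\mapsto X^\zeta$ is Borel.

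The closure of each chain is connected and meets $R$, so $C^\zeta$ is connected. Each lens boundary is a simple closed curve. Suppose that $X^\zeta$ were split into two nonempty disjoint closed sets. Adding each lens to the set that contains its boundary would, by the observation, split $C^\zeta$ in the same way. Hence $X^\zeta$ is a continuum. Over the interior of each $J_v$ it consists of finitely many arcs, and the union of the $J_v$ is dense in $[-1,1]$. So $X^\zeta$ has empty interior and is one-dimensional.

We claim that the lens boundaries are the only simple closed curves in $X^\zeta$. Let $\Sigma\subset X^\zeta$ be such a curve, bounding an open disk $\Delta$. Call a point \textbf{outer} if it lies over the interior of some $J_v$ and is not in $C^\zeta$. An outer point can be joined to infinity outside $C^\zeta$: move horizontally away from the line $x=x_v$ until $r_v<|x-x_v|<2r_v$, and then vertically away from $R$. So $\Delta$ contains no outer point.

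The outer points and the points of the lenses together are dense in $[-1,1]\times\R$. Hence $\Delta$ meets a lens $O$. Since $O$ is connected and misses $\Sigma$, we have $O\subset\Delta$. Every point of $\partial O$ is a limit of outer points, so it is not in $\Delta$. Thus $\partial O\subset\Sigma$, and the two simple closed curves coincide. This proves the claim.

By the claim, every homeomorphism $X^\zeta\to X^{\zeta'}$ maps the lens boundaries onto the lens boundaries, and hence $B^\zeta$ onto $B^{\zeta'}$. Lemma \ref{backward} then shows that $\zeta$ and $\zeta'$ lie in the same orbit. Conversely, if they lie in the same orbit, the homeomorphism of Lemma \ref{forward} maps $O^\zeta$ onto $O^{\zeta'}$ and preserves $R$, so it maps $X^\zeta$ onto $X^{\zeta'}$.
\end{proof}

\end{document}
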